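# Mean field control with Coulomb interaction and common noise: convergence and large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the optimal control of $N$ Brownian particles on the three-dimensional torus which repel each other through the Coulomb force and may share a common noise. The controls are arbitrary square-integrable adapted processes, and the mean field cost is only continuous. We prove that the value functions converge to the value of the mean field control problem, and that Lipschitz feedbacks are asymptotically optimal. For a quadratic Lagrangian this gives the full dynamical large deviation principle for the Coulomb gas, with a lower bound valid at every path. The obstacle is that the energy and entropy estimates are supercritical, and do not allow a path of finite cost to be smoothed. We overcome it with a functional inequality: the mean square of the Coulomb force that a density exerts on itself controls its concentration at every scale, with the critical exponent. The proof adapts a variational argument from the theory of Riesz transforms.

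## 1. Introduction

### 1.1 The $N$-particle and mean field control problems

Let $g$ be the Coulomb potential on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, that is, the zero-mean solution of $-\Delta g=\delta_0-1$, and let $K=-Dg$. Consider the controlled system

$$
dX^i_t=\Big(\alpha^i_t+\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\Big)dt+\sqrt2\,dW^i_t+\sigma^0dW^0_t,\qquad X_0^i=x^i. \tag{1.1}
$$

Here $W^1,\dots,W^N$ are idiosyncratic noises, $W^0$ is a common noise, and $\sigma^0\ge0$. A planner who observes the whole system solves

$$
V^N(\mathbf x)=\inf_{\boldsymbol\alpha}\mathbb E\Big[\int_0^T\frac1N\sum_{i=1}^NL(X^i_t,\alpha^i_t)\,dt+\mathcal G\big((m^N_{\mathbf X_t})_{t\le T}\big)\Big],\qquad m^N_{\mathbf x}=\frac1N\sum_{i=1}^N\delta_{x^i}. \tag{1.2}
$$

The usual choice is $\mathcal G(m)=\int_0^TF(m_t)\,dt+G(m_T)$.

In the frame that moves with the common noise, the empirical measure should be described for large $N$ by the controlled Nernst–Planck equation

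$$
\partial_tm=\Delta m-\operatorname{div}\big(m(\alpha+E_m)\big),\qquad E_m=K*m. \tag{1.3}
$$

Let $U(m_0)$ be the value of the corresponding control problem, defined in Section 2.1. The convergence problem asks whether $V^N(\mathbf x^N)\to U(m_0)$ when $m^N_{\mathbf x^N}\to m_0$.

### 1.2 Existing results on the convergence problem

For regular interactions, convergence was proved by compactness in [BDF, La, DPT]. Rates without convexity were obtained in [CDJS, DDJ]. Cecchin, Daudin, Jackson and Martini [CDJM] allowed common noise and degenerate idiosyncratic noise, and Munoz [Mu] found the optimal rate for Lipschitz costs and nondegenerate noise. These results require the data to be continuous in the measure, which excludes (1.1).

Without control, the mean field limit for Coulomb systems is known from the modulated energy method of Serfaty [Se] and its extension to noisy systems by Bresch, Jabin and Wang [BJW]. These methods compare the particles with a regular solution. The planner in (1.2), however, can act at the microscopic scale, and controls of bounded cost need not produce regular solutions of (1.3).

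For $L=|a|^2/4$ and $\sigma^0=0$, convergence for all bounded continuous $\mathcal G$ is the Laplace principle for the uncontrolled system. For regular interactions this goes back to Dawson and Gärtner [DG]. Singular cases include logarithmic repulsion on the line [Fo], two-dimensional vortices [CG], and a class of mildly singular kernels [HHMT].

The work closest to ours is by Hess-Childs [HC], on Riesz potentials $|z|^{-s}$ with $0\le s<d-2$. It gives a complete large deviation principle in the logarithmic case, and for $s>0$ an upper bound together with a partial lower bound. The Coulomb case $d=3$, $s=1$ lies outside this range. To our knowledge, neither the convergence of (1.2) nor the full large deviation principle was known for it.

The gap between all finite-cost paths and regular ones is a recurring difficulty (see [FG]), and it can be real. Heydecker [He] showed that the predicted rate function for Kac's model is wrong. In mean field control without noise, Lipschitz feedbacks can be strictly suboptimal [CDJM, Section 6].

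### 1.3 Our contribution

We assume that $m_0$ has a bounded density and that the initial configurations have bounded energy. Theorem 2.4 states that

$$
V^N(\mathbf x^N)\longrightarrow U(m_0),
$$

and that the value $U(m_0)$ is unchanged if only Lipschitz feedbacks are allowed. No convexity or smoothness of $\mathcal G$ is needed, and the horizon is arbitrary. Theorem 2.5 is the full large deviation principle for the three-dimensional Coulomb gas.

Both results rest on Theorem 2.6. For a probability density $m\in L^3$ and the partition of $\mathbb T^3$ into dyadic cubes $Q$ of any side $r$, it states that

$$
\sum_Q\frac{m(Q)^3}{r^4}\le C\Big(1+\int|E_m|^2\,dm\Big). \tag{1.4}
$$

The exponent is sharp, as the uniform density on a ball of radius $r$ shows. The estimate cannot be summed over scales, as the uniform density on a thin slab shows.

### 1.4 Strategy of the proof

The two inequalities exchange the roles they have in [CDJM]. Here $U\le\liminf V^N$ is the easy one, and it follows from compactness. For the reverse inequality, a weak solution of (1.3) must be replaced by a regular one of almost the same cost.

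Applying the heat semigroup to (1.3) produces the commutator

$$
\mathcal R_\tau[m]=e^{\tau\Delta}(mE_m)-m^\tau E_{m^\tau},\qquad m^\tau=e^{\tau\Delta}m. \tag{1.5}
$$

Cancelling it with an additional control costs $\iint|\mathcal R_\tau|^2/m^\tau$. At each time this is governed by the left side of (1.4) at scales near $r=\sqrt\tau$. The situation resembles the energy flux in Onsager's problem [CET].

The classical estimates do not control this quantity. A bump of radius $r$ and mass $r^{1/2}$ has energy of order one, squared $L^2$ norm $r^{-2}$ and Fisher information $r^{-3/2}$. For this bump the left side of (1.4) is of order $r^{-5/2}$.

One further quantity is available, the energy dissipation $\iint|E_m|^2\,dm\,dt$. It is hard to use because the forces in $E_m$ may cancel. The same difficulty arises in the David–Semmes problem, and we borrow the method invented by Eiderman, Nazarov and Volberg [ENV] and developed in [NTV, JNRT]. One removes mass from $m$ in an optimal way, and then extends the first-order condition from the support to the whole space by a maximum principle. We run this argument with a family of convex functions indexed by a level, and integrate over the levels to obtain (1.4). No theorem from those papers is used.

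### 1.5 Possible extensions and limitations of the method

We obtain no rate. Inequality (1.4) is critical, and the commutator vanishes only by dominated convergence.

The idiosyncratic noise must be nondegenerate. It rules out microscopic clustering, and it makes the limiting measures absolutely continuous. Absolute continuity is essential in (1.4): for the uniform measure on a coordinate circle, the principal value of the force vanishes while the left side equals $r^{-2}$.

The restriction to three dimensions matters in Lemmas 4.1 and 5.1. The proof of (1.4) uses the harmonicity of $K$, so it does not cover other Riesz kernels.

### 1.6 Organization of the paper

Section 2 contains the definitions and the main results. Section 3 proves (1.4), and Section 4 uses it to regularize (1.3). Sections 5 and 6 prove the easy and hard inequalities. Section 7 treats large deviations.

## 2. Notation, preliminaries, and main results

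**Measures and paths.** For $z\in\mathbb T^3$, $|z|$ is the distance to the origin, and $\mathbb B(x,r)$ denotes a ball. We equip $\mathcal P(\mathbb T^3)$ with the $1$-Wasserstein distance $\mathbf d_1$ and set $\mathcal C=C([0,T];\mathcal P(\mathbb T^3))$. Measures are identified with their densities when these exist. The constants $C,c$ are absolute in Section 3 and in Lemma 4.2. Elsewhere they may depend on the data, but not on $N$.

**The Coulomb kernel.** The function $g$ is even and smooth away from $0$, and $g-(4\pi|z|)^{-1}$ is smooth near $0$. Hence $g$ is bounded below, $K$ is odd, and $|K(z)|\le C|z|^{-2}$. Away from $0$ we have $\Delta g=1$ and $\Delta K=0$. For $\mu\in L^1$,

$$
\operatorname{div}E_\mu=\mu-\int\mu,\qquad \Delta E_\mu=D\mu. \tag{2.1}
$$

The map $\mu\mapsto E_\mu$ is bounded from $L^q$ to $W^{1,q}$ for $1<q<\infty$.

The heat semigroup acts on periodic functions by convolution on $\mathbb R^3$ with $p_\tau(z)=(4\pi\tau)^{-3/2}e^{-|z|^2/4\tau}$. The formula $g=\int_0^\infty(e^{t\Delta}\delta_0-1)\,dt$ gives, for $r=\sqrt\tau\le1$,

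$$
|D(e^{\tau\Delta}K)(z)|\le C(r+|z|)^{-3},\qquad z\in\mathbb T^3, \tag{2.2}
$$

and

$$
(E_\mu-e^{\tau\Delta}E_\mu)(y)=\int_{\mathbb R^3}S_\tau(y-z)\mu(z)\,dz,\qquad |S_\tau(z)|\le C|z|^{-2}e^{-|z|^2/8\tau}. \tag{2.3}
$$

Here $S_\tau=-\int_0^\tau Dp_t\,dt$ is odd.

### 2.1 Problem statement

Both problems are posed in the weak formulation. We write $B_t=\sigma^0W^0_t$, and $m^B_t=(\mathrm{Id}+B_t)_\#m_t$ for $m\in\mathcal C$.

**The definition of $V^N$.** The infimum in (1.2) runs over all filtered probability spaces carrying independent Brownian motions $W^0,\dots,W^N$, and all progressively measurable controls with $\mathbb E\int_0^T\sum_i|\alpha^i_t|^2dt<\infty$. Lemma 5.1 shows that (1.1) is well posed when the $x^i$ are distinct. The energy of a configuration is

$$
\mathcal H_N(\mathbf x)=\frac1{2N^2}\sum_{i\ne j}g(x^i-x^j).
$$

**The definition of $U$.** As in [CDJM], we remove the common noise from the dynamics by a translation.

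**Definition 2.1.** A pair $(m,\alpha)$, with $m\in\mathcal C$ and $\alpha$ a Borel vector field, is *admissible* if $m$ starts from $m_0$, $m_t$ has a density for almost every $t$,

$$
\mathcal A(m,\alpha):=\int_0^T\!\!\int\big(|\alpha_t|^2+|E_{m_t}|^2\big)\,dm_t\,dt<\infty,
$$

and (1.3) holds in the sense of distributions.

A *mean field control* is a random admissible pair with $\mathbb E\mathcal A(m,\alpha)<\infty$, defined on a filtered probability space carrying a Brownian motion $W^0$. We require that $m_t$ and the restriction of the measure $\alpha_sm_s\,ds$ to $[0,t]$ be $\mathcal F_t$-measurable for each $t$.

A mean field control $(\mu,\beta)$ is *regular* if the density $\mu$ is bounded by a deterministic constant, $\beta$ is progressively measurable, and $\mathbb E\int_0^T\|\beta_t\|_{C^1}^2dt<\infty$.

We set

$$
\mathcal J(m,\alpha)=\mathbb E\int_0^T\!\!\int L(x+B_t,\alpha_t(x))\,m_t(dx)\,dt,\qquad U(m_0)=\inf_{(m,\alpha)}\big\{\mathcal J(m,\alpha)+\mathbb E\,\mathcal G(m^B)\big\}.
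$$

We write $\mathcal J^N(\boldsymbol\alpha)$ for the expected running cost in (1.2).

### 2.2 Assumptions and main results

**Assumption 2.2.**

1. The function $L$ is continuous and convex in $a$, and for some $C_L>0$,
$$
C_L^{-1}|a|^2-C_L\le L(x,a)\le C_L(1+|a|^2),\qquad |L(x,a)-L(y,a)|\le C_L|x-y|(1+|a|^2).
$$
2. The functional $\mathcal G:\mathcal C\to\mathbb R$ is bounded and continuous.
3. The measure $m_0$ has a bounded density. The configurations $\mathbf x^N$ have distinct coordinates, $m^N_{\mathbf x^N}\to m_0$, and $\sup_N\mathcal H_N(\mathbf x^N)<\infty$.

**Remark 2.3.** Condition 3 holds almost surely for independent samples from $m_0$. The initial energies need not converge to the energy of $m_0$.

**Theorem 2.4.** *Under Assumption 2.2,*

$$
\lim_{N\to\infty}V^N(\mathbf x^N)=U(m_0).
$$

*Moreover:*

1. *The infimum defining $U(m_0)$ is attained, and it equals the infimum over regular controls.*
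2. *For every $\varepsilon>0$ there is a regular control $(\mu,\beta)$ such that the feedback $\alpha^i_t=\beta_t(X^i_t-B_t)$ is $\varepsilon$-optimal for all large $N$.*
3. *For controls whose costs are $V^N(\mathbf x^N)+o(1)$, the laws of the empirical flows are tight on $\mathcal C$. Every limit point is the law of $m^B$ for an optimal mean field control $(m,\alpha)$.*

For $m\in\mathcal C$, define

$$
\mathcal I(m)=\inf\Big\{\frac14\int_0^T\!\!\int|\alpha_t|^2\,dm_t\,dt:\ (m,\alpha)\text{ is admissible}\Big\},\qquad \inf\emptyset=+\infty.
$$

**Theorem 2.5.** *Assume condition 3 of Assumption 2.2, and let $m^N$ be the empirical flow of (1.1) with $\boldsymbol\alpha=0$ and $\sigma^0=0$. Then $\mathcal I$ has compact sublevel sets, and for every Borel set $\mathcal B\subset\mathcal C$,*

$$
-\inf_{\operatorname{int}\mathcal B}\mathcal I\le\liminf_{N\to\infty}\frac1N\log\mathbb P(m^N\in\mathcal B)\le\limsup_{N\to\infty}\frac1N\log\mathbb P(m^N\in\mathcal B)\le-\inf_{\overline{\mathcal B}}\mathcal I.
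$$

Finally, let $\mathcal Q_k$ be the family of dyadic cubes of side $2^{-k}$, and set

$$
\Theta_k(m)=2^{4k}\sum_{Q\in\mathcal Q_k}m(Q)^3,\qquad \mathcal D(m)=\int|E_m|^2\,dm.
$$

**Theorem 2.6.** *There is an absolute constant $C$ such that every probability density $m\in L^3(\mathbb T^3)$ satisfies*

$$
\sup_{k\ge0}\Theta_k(m)\le C\big(1+\mathcal D(m)\big).
$$

## 3. The concentration estimate

In this section we fix a probability density $m\in L^3$ and prove Theorem 2.6.

### 3.1 Concentration near one scale

For $r=2^{-k}$, define

$$
\kappa_r(z)=\min\Big\{\frac1{r|z|},\frac r{|z|^3}\Big\},\qquad P_r=\kappa_r*m.
$$

**Lemma 3.1.** *We have*

$$
\Theta_k\le4^{-k}\|m\|_{L^3}^3,\qquad \|P_r\|_{L^2(m)}\le C\sum_{l\ge0}2^{-|l-k|}\Theta_l^{1/2}.
$$

*Proof.* The first bound follows from $m(Q)^3\le r^6\int_Qm^3$.

On the shell $2^{-l-1}<|z|\le2^{-l}$ we have $\kappa_r(z)\le C2^{-|l-k|}4^l$. Hence

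$$
P_r(x)\le C\sum_{l\ge0}2^{-|l-k|}\,4^l\,m(\mathbb B(x,2^{-l})).
$$

The ball $\mathbb B(x,2^{-l})$ is covered by the cube of $\mathcal Q_l$ containing $x$ and its neighbours. Young's inequality therefore gives $\int16^l\,m(\mathbb B(x,2^{-l}))^2\,dm(x)\le C\Theta_l$. We conclude by Minkowski's inequality. ∎

In particular, $\Theta^*:=\sup_k\Theta_k$ is finite, and

$$
\int P_r^2\,dm\le C\Theta^*. \tag{3.1}
$$

### 3.2 A variational problem and a maximum principle

Define $\zeta$ on $[0,\infty)$ by $\zeta(0)=\zeta'(0)=0$ and $\zeta''(t)=\min\{t,t^{-1/2}\}$. Then $\zeta(t)$ is comparable to $\min\{t^3,t^{3/2}\}$, and $\zeta'(t)$ to $\min\{t^2,t^{1/2}\}$. For $\lambda\ge1$, put

$$
\Psi(\xi)=\Psi_\lambda(\xi)=\lambda^2\zeta(|\xi|/\lambda),\qquad\xi\in\mathbb R^3.
$$

This is a convex $C^2$ function with bounded Hessian. It satisfies

$$
\Psi(\xi)\ge c\lambda^{1/2}|\xi|^{3/2}-\lambda^2,\qquad 0\le D\Psi(\xi)\cdot\xi\le C\Psi(\xi). \tag{3.2}
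$$

Since $(\zeta')^3\le C\zeta$, Young's inequality gives, for all $s\ge0$ and $\eta>0$,

$$
|D\Psi(\xi)|\,s\le\eta\lambda^{1/2}s^{3/2}+C_\eta\Psi(\xi). \tag{3.3}
$$

Since $\int_0^\infty t^{-3}\zeta(t)\,dt<\infty$, we also have

$$
\int_1^\infty\Psi_\lambda(\xi)\,\frac{d\lambda}\lambda\le C|\xi|^2. \tag{3.4}
$$

For $\mu\in L^3$, define

$$
\Phi(\mu)=\Phi_\lambda(\mu)=\int\Psi(E_\mu)\,\mu,\qquad Z_\mu=\Psi(E_\mu)-K*\big(\mu\,D\Psi(E_\mu)\big),
$$

where the convolution includes a scalar product. We have $E_\mu\in W^{1,3}\subset L^6$ and $\mu D\Psi(E_\mu)\in L^2$, so $Z_\mu\in H^1$. Because $K$ is odd, the derivative of $\Phi$ in a direction $\nu\in L^3$ is

$$
\frac d{d\epsilon}\Big|_{\epsilon=0}\Phi(\mu+\epsilon\nu)=\int\Psi(E_\mu)\,\nu+\int D\Psi(E_\mu)\cdot E_\nu\,\mu=\int Z_\mu\,\nu. \tag{3.5}
$$

**Lemma 3.2.** *For every Borel set $\Gamma$ there is a function $\mu$ with $0\le\mu\le m$ such that*

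$$
\Phi(\mu)+\lambda^2\int_\Gamma(m-\mu)\le\Phi(m), \tag{3.6}
$$

*and*

$$
Z_\mu\le0\ \text{ a.e. on }\{\mu>0\}\setminus\Gamma,\qquad Z_\mu\le\lambda^2\ \text{ a.e. on }\mathbb T^3. \tag{3.7}
$$

*Proof.* The set $\{0\le\mu\le m\}$ is weakly compact in $L^3$. If $\mu_n$ converges weakly to $\mu$ in $L^3$, then $E_{\mu_n}\to E_\mu$ strongly in $L^3$, and so $\Psi(E_{\mu_n})\to\Psi(E_\mu)$ in $L^{3/2}$. Thus the left side of (3.6) is weakly continuous, and it has a minimizer $\mu$ in this set. Comparison with $m$ gives (3.6).

Write $E=E_\mu$ and $Z=Z_\mu$. For every Borel set $S$, the variation $\nu=-\mu1_S$ is allowed. By (3.5),

$$
Z\le\lambda^21_\Gamma\quad\text{a.e. on }\{\mu>0\}. \tag{3.8}
$$

To extend this bound, we use the identity

$$
\Delta Z=\sum_{j=1}^3D^2\Psi(E)\,\partial_jE\cdot\partial_jE-\mu\operatorname{tr}\big(D^2\Psi(E)\,DE\big). \tag{3.9}
$$

For smooth $\mu$ it follows from (2.1) and $\Delta(K*\psi)=\operatorname{div}\psi$, because the two terms $D\Psi(E)\cdot D\mu$ cancel. It extends to $\mu\in L^3$ by density, and its right side belongs to $L^{3/2}$.

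By (3.8), $\mu=0$ almost everywhere on $\{Z>\lambda^2\}$. On that set, (3.9) and the convexity of $\Psi$ give $\Delta Z\ge0$. Testing with $(Z-\lambda^2)_+\in H^1\subset L^6$ yields

$$
\int|D(Z-\lambda^2)_+|^2=-\int(Z-\lambda^2)_+\,\Delta Z\le0.
$$

Hence $(Z-\lambda^2)_+$ is constant. If $\mu\not\equiv0$, the constant is zero by (3.8). If $\mu\equiv0$, then $Z=0$. ∎

### 3.3 An estimate on the level sets

Fix $r=2^{-k}\le1/16$ and a constant $A\ge200$, to be chosen below. Let $\Gamma_\lambda$ be the union of the cubes $Q\in\mathcal Q_k$ with $m(Q)>A\lambda r^2$. Let $\Gamma^*_\lambda$ be the set of points within distance $5r$ of $\Gamma_\lambda$.

A cube that meets $\Gamma^*_\lambda$ either belongs to $\Gamma_\lambda$, or has less mass than a cube of $\Gamma_\lambda$ within distance $5r$. Therefore

$$
m(\Gamma^*_\lambda)\le Cm(\Gamma_\lambda). \tag{3.10}
$$

**Lemma 3.3.** *There is an absolute choice of $A$ such that, for all $\eta>0$ and $\lambda\ge1$,*

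$$
\lambda^2m(\Gamma_\lambda)\le C_\eta\Phi_\lambda(m)+\eta\lambda^{1/2}\int_{\Gamma^*_\lambda}P_r^{3/2}\,dm. \tag{3.11}
$$

*Proof.* We drop the index $\lambda$. We may assume that

$$
\Phi(m)<\tfrac14\lambda^2m(\Gamma), \tag{3.12}
$$

since otherwise there is nothing to prove. Take $\mu$ from Lemma 3.2, and write $E=E_\mu$ and $Z=Z_\mu$. Let $\rho$ be the uniform probability density on $\mathbb B(0,4r)$, and set

$$
\chi=\big(1-\operatorname{dist}(\cdot,\Gamma)/r\big)_+,\qquad \nu=\rho*(\chi\mu)-\chi\mu.
$$

We estimate $\int Z\nu$ from both sides.

*Step 1: the upper bound.* Since $\chi=1$ on $\Gamma$, the first part of (3.7) gives $\int(1-\chi)Z\mu\le0$. Together with (3.5) and (3.2), this implies

$$
\int Z\chi\mu\ge\int Z\mu=\int\big(\Psi(E)+D\Psi(E)\cdot E\big)\mu\ge0.
$$

The second part of (3.7) and (3.10) now give

$$
\int Z\nu\le\lambda^2\int\chi\mu\le C\lambda^2m(\Gamma). \tag{3.13}
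$$

*Step 2: the lower bound.* By the mean value property, the kernel $\rho*K-K$ vanishes outside $\mathbb B(0,4r)$. It is bounded by $C|z|^{-2}$. Since $E_\nu=(\rho*K-K)*(\chi\mu)$ and $\chi$ is $r^{-1}$-Lipschitz,

$$
|E_\nu-\chi(\rho*E-E)|(x)\le C1_{\Gamma^*}(x)\int_{\mathbb B(x,4r)}\frac{\mu(y)}{r|x-y|}\,dy\le C1_{\Gamma^*}(x)P_r(x).
$$

Inserting this in (3.5), we obtain

$$
\int Z\nu\ge\int\Big[\rho*\Psi(E)-\Psi(E)+D\Psi(E)\cdot(\rho*E-E)\Big]\chi\mu-C\int_{\Gamma^*}|D\Psi(E)|\,P_r\,\mu.
$$

Put $h=\rho*|E|$. By (3.2) and Jensen's inequality, $\rho*\Psi(E)\ge c\lambda^{1/2}h^{3/2}-\lambda^2$. By (3.3),

$$
|D\Psi(E)\cdot(\rho*E)|\le\tfrac c2\lambda^{1/2}h^{3/2}+C\Psi(E).
$$

The bracket is therefore at least $\frac c2\lambda^{1/2}h^{3/2}-\lambda^2-C\Psi(E)$.

We apply (3.3) to the last integral as well, and use $\mu\le m$ and $\Phi(\mu)\le\Phi(m)$. Combining the result with (3.13) gives

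$$
c\lambda^{1/2}\int_\Gamma h^{3/2}\mu\le C\lambda^2m(\Gamma)+C_\eta\Phi(m)+\eta\lambda^{1/2}\int_{\Gamma^*}P_r^{3/2}\,dm. \tag{3.14}
$$

Here $c$ and $C$ depend on neither $A$ nor $\eta$.

*Step 3: the field is large near heavy cubes.* Let $Q\in\mathcal Q_k$ and $x\in Q$. The function $\varphi=(1-\operatorname{dist}(\cdot,Q)/r)_+$ is supported in $\mathbb B(x,4r)$. Testing the divergence equation in (2.1) with $\varphi$ gives

$$
\mu(Q)\le-\int D\varphi\cdot E+\int\varphi\le Cr^2h(x)+27r^3.
$$

Consequently, $h\ge cA\lambda$ on every cube $Q\subset\Gamma$ for which $\mu(Q)\ge m(Q)/2$.

By (3.6) and (3.12), $\int_\Gamma(m-\mu)\le m(\Gamma)/4$. The cubes of $\Gamma$ with $\mu(Q)<m(Q)/2$ therefore have total $m$-mass at most $m(\Gamma)/2$. The remaining cubes of $\Gamma$ have total $\mu$-mass at least $m(\Gamma)/4$.

Thus the left side of (3.14) is at least $cA^{3/2}\lambda^2m(\Gamma)$. Choosing $A$ large absorbs the first term on the right and proves (3.11). ∎

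*Proof of Theorem 2.6.* For $k\le3$, the bound $\Theta_k\le2^{4k}$ suffices. For $k\ge4$, integrate (3.11) against $d\lambda/\lambda$ on $[1,\infty)$.

The left side becomes

$$
\frac12\sum_{Q\in\mathcal Q_k}m(Q)\Big(\frac{m(Q)^2}{A^2r^4}-1\Big)_+\ge\frac{\Theta_k}{2A^2}-\frac12.
$$

By (3.4), the first term on the right contributes at most $C_\eta\mathcal D(m)$.

If $x\in\Gamma^*_\lambda$, then $m(\mathbb B(x,7r))\ge\lambda r^2$, so $\lambda\le CP_r(x)$. It follows that

$$
\int_1^\infty\lambda^{1/2}1_{\Gamma^*_\lambda}(x)\,\frac{d\lambda}\lambda\le CP_r(x)^{1/2}.
$$

By (3.1), the last term in (3.11) contributes at most $C\eta\Theta^*$. Taking the supremum over $k$, we find

$$
\Theta^*\le C_\eta\big(1+\mathcal D(m)\big)+C\eta\,\Theta^*.
$$

Since $\Theta^*<\infty$, we conclude by choosing $\eta$ small. ∎

## 4. The regularization procedure

Throughout this section $\tau=4^{-k}$ and $r=\sqrt\tau$, and limits as $\tau\to0$ are taken along this sequence. We repeatedly use the following consequence of the Cauchy–Schwarz inequality:

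$$
\int\frac{|e^{\tau\Delta}(bm)|^2}{m^\tau}\,dx\le\int|b|^2\,dm. \tag{4.1}
$$

### 4.1 Some technical lemmas

The first lemma is the standard entropy estimate.

**Lemma 4.1.** *Suppose that $m\in\mathcal C$ starts from $m_0\in L^\infty$ and solves $\partial_tm=\Delta m-\operatorname{div}(bm)$, where $\int_0^T\int|b|^2dm_t\,dt<\infty$. Then $\int_0^T\|m_t\|_{L^3}\,dt<\infty$.*

*Proof.* The density $m^\tau$ is positive, smooth in space, and absolutely continuous in time. By (4.1),

$$
\frac d{dt}\int m^\tau\log m^\tau\le-\frac12\int\frac{|Dm^\tau|^2}{m^\tau}+\frac12\int|b|^2\,dm.
$$

The entropy is nonnegative, and initially it is at most $\log\|m_0\|_\infty$. Hence $\sqrt{m^\tau}$ is bounded in $L^2(0,T;H^1)$, uniformly in $\tau$. The embedding $H^1\subset L^6$ and Fatou's lemma give the claim. ∎

**Lemma 4.2.** *For every probability density $m\in L^3$, the commutator (1.5) satisfies*

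$$
\int\frac{|\mathcal R_\tau[m]|^2}{m^\tau}\,dx\le C\int P_r^2\,dm.
$$

*Proof.* We extend all functions periodically to $\mathbb R^3$. Write $p=p_\tau$, $E=E_m$, $E^\tau=e^{\tau\Delta}E$, and $\ell(z)=1+|z|/r$ for $z\in\mathbb R^3$. Then $\mathcal R_\tau=I+II$, where

$$
I(x)=\int p(x-y)\big(E^\tau(y)-E^\tau(x)\big)m(y)\,dy,\qquad II(x)=\int p(x-y)(E-E^\tau)(y)\,m(y)\,dy.
$$

Note that $r(r+|z|)^{-3}\le\kappa_r(z)$. For $w$ on the segment joining $x$ and $y$, (2.2) gives

$$
|DE^\tau(w)|\le C\int_{\mathbb T^3}\frac{m(dz)}{(r+|w-z|)^3}\le\frac Cr\,\ell(x-y)^3P_r(y).
$$

Hence $|E^\tau(y)-E^\tau(x)|\le C\ell(x-y)^4P_r(y)$.

For the second term, (2.3) and the oddness of $S_\tau$ give

$$
II(x)=\frac12\iint\big(p(x-y)-p(x-z)\big)S_\tau(y-z)\,m(y)m(z)\,dy\,dz.
$$

By symmetry it suffices to consider the region $|x-y|\le|x-z|$. There,

$$
0\le p(x-y)-p(x-z)\le p(x-y)\frac{|x-z|^2-|x-y|^2}{4\tau}\le p(x-y)\,\ell(x-y)\,\ell(y-z)\frac{|y-z|}r.
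$$

By (2.3), the periodization of $\ell(z)|z||S_\tau(z)|/r$ is at most $C\kappa_r$. Combining the two terms, we obtain

$$
|\mathcal R_\tau(x)|\le C\int p(x-y)\,\ell(x-y)^4P_r(y)\,m(y)\,dy.
$$

The Cauchy–Schwarz inequality gives

$$
\frac{|\mathcal R_\tau(x)|^2}{m^\tau(x)}\le C\int p(x-y)\,\ell(x-y)^8P_r(y)^2\,m(y)\,dy.
$$

We integrate over $x\in\mathbb T^3$ and use $\int p\,\ell^8\le C$. ∎

The next proposition is the only place where Theorem 2.6 is used.

**Proposition 4.3.** *For every admissible pair $(m,\alpha)$, the quantity*

$$
\varepsilon_\tau(m):=\int_0^T\!\!\int\frac{|\mathcal R_\tau[m_t]|^2}{m^\tau_t}\,dx\,dt
$$

*is at most $C(1+\mathcal A(m,\alpha))$, and it tends to $0$ as $\tau\to0$.*

*Proof.* By Lemma 4.1, $m_t\in L^3$ for almost every $t$. For such $t$, Lemmas 4.2 and 3.1 bound the inner integral by

$$
C\Big(\sum_{l\ge0}2^{-|l-k|}\Theta_l(m_t)^{1/2}\Big)^2.
$$

This tends to $0$ as $k\to\infty$, because $\Theta_l(m_t)\le4^{-l}\|m_t\|^3_{L^3}$. By Theorem 2.6 it is at most $C(1+\mathcal D(m_t))$, which is integrable in time. Dominated convergence completes the proof. ∎

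### 4.2 Approximation by regular controls

**Proposition 4.4.** *For every mean field control $(m,\alpha)$ there are regular controls $(\mu^{(\tau)},\beta^{(\tau)})$ on the same probability space such that $\mu^{(\tau)}\to m$ in $\mathcal C$ almost surely, and*

$$
\limsup_{\tau\to0}\mathcal J(\mu^{(\tau)},\beta^{(\tau)})\le\mathcal J(m,\alpha).
$$

*They are deterministic if $(m,\alpha)$ is.*

*Proof.* Let $\tau<T$, and omit the superscript $(\tau)$. For $t<\tau$, set

$$
\mu_t=e^{t\Delta}m_0,\qquad\beta_t=-E_{\mu_t}.
$$

For $t\ge\tau$, write $s=t-\tau$ and set

$$
\mu_t=m^\tau_s,\qquad\tilde\beta_t=\frac{e^{\tau\Delta}(\alpha_sm_s)}{m^\tau_s},\qquad\beta_t=\tilde\beta_t+\frac{\mathcal R_\tau[m_s]}{m^\tau_s}.
$$

The path $\mu$ is continuous at time $\tau$. Applying $e^{\tau\Delta}$ to (1.3) shows that $(\mu,\beta)$ solves (1.3). The pair is adapted, and $\mu\to m$ in $\mathcal C$.

We check regularity. The density $\mu$ is bounded by a deterministic constant. For $t<\tau$, we have $\|\beta_t\|_\infty\le C$, and (2.2) gives $\|D\beta_t\|_\infty\le C\log(2/t)$. For $t\ge\tau$, we have $m^\tau_s\ge c_\tau>0$, and so

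$$
\|\beta_t\|_{C^1}\le C_\tau\Big(1+\int\big(|\alpha_s|+|E_{m_s}|\big)\,dm_s\Big).
$$

Hence $(\mu,\beta)$ is regular.

The running cost on $[0,\tau]$ is $O(\tau)$. For $t\ge\tau$, Jensen's inequality and Assumption 2.2 give

$$
\int L(x+B_t,\tilde\beta_t)\,d\mu_t\le\int L(x+B_s,\alpha_s)\,dm_s+C\big(\sqrt\tau+|B_t-B_s|\wedge1\big)\int(1+|\alpha_s|^2)\,dm_s.
$$

After integration in time and expectation, the last term tends to $0$ by dominated convergence. Since $L$ is bounded below, omitting the times $s\in[T-\tau,T]$ increases the cost by at most $C\tau$.

Finally, convexity and quadratic growth imply

$$
|L(x,a)-L(x,a')|\le C(1+|a|+|a'|)|a-a'|.
$$

By (4.1), $\tilde\beta$ is bounded in $L^2(d\mathbb P\,dt\,d\mu_t)$. By Proposition 4.3 and dominated convergence,

$$
\mathbb E\int_\tau^T\!\!\int|\beta_t-\tilde\beta_t|^2\,d\mu_t\,dt\le\mathbb E\,\varepsilon_\tau(m)\longrightarrow0.
$$

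Replacing $\tilde\beta$ by $\beta$ therefore changes the cost by $o(1)$. ∎

### 4.3 Weak–strong uniqueness

**Proposition 4.5.** *Let $\beta\in L^2(0,T;C(\mathbb T^3;\mathbb R^3))$. If $(m,\beta)$ and $(\mu,\beta)$ are admissible and $\mu$ is bounded, then $m=\mu$.*

*Proof.* We have

$$
\partial_tm^\tau=\Delta m^\tau-\operatorname{div}\big(m^\tau(\beta+E_{m^\tau})+\mathcal S_\tau\big),\qquad \mathcal S_\tau=\mathcal R_\tau[m]+e^{\tau\Delta}(\beta m)-\beta m^\tau.
$$

By the Cauchy–Schwarz inequality,

$$
\int\frac{|e^{\tau\Delta}(\beta_tm_t)-\beta_tm_t^\tau|^2}{m_t^\tau}\le\sup_y\int p_\tau(z)\,|\beta_t(y+z)-\beta_t(y)|^2\,dz.
$$

The right side tends to $0$ and is at most $4\|\beta_t\|_\infty^2$. Together with Proposition 4.3, this shows that

$$
\int_0^T\!\!\int\frac{|\mathcal S_\tau|^2}{m^\tau}\longrightarrow0. \tag{4.2}
$$

The difference $w=m^\tau-\mu$ has zero mean, belongs to $L^2(0,T;L^2)$, and satisfies $\partial_tw\in L^2(0,T;H^{-2})$. We may therefore test its equation with $g*w$. Using $\int w\,(g*w)=\|E_w\|^2_{L^2}$, we find

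$$
\begin{aligned}
\frac12\frac d{dt}\|E_w\|_{L^2}^2
&=-\|w\|_{L^2}^2-\int m^\tau|E_w|^2-\int w(\beta+E_\mu)\cdot E_w-\int\mathcal S_\tau\cdot E_w\\
&\le\frac14\|\beta+E_\mu\|_\infty^2\|E_w\|_{L^2}^2+\frac14\int\frac{|\mathcal S_\tau|^2}{m^\tau}.
\end{aligned}
$$

The coefficient $\|\beta+E_\mu\|^2_\infty$ is integrable in time and does not depend on $\tau$. Also $w_0=e^{\tau\Delta}m_0-m_0\to0$ in $L^2$. Gronwall's lemma and (4.2) give $E_w\to0$ in $L^2$ at every time. Hence $m=\mu$. ∎

## 5. The easy inequality

We work in the moving frame, and set

$$
Y^i_t=X^i_t-B_t,\qquad E^i_t=\frac1N\sum_{j\ne i}K(Y^i_t-Y^j_t),\qquad m^N_t=m^N_{\mathbf Y_t}.
$$

Then $dY^i_t=(\alpha^i_t+E^i_t)\,dt+\sqrt2\,dW^i_t$. The second estimate below uses a test function of the kind employed in [FJ].

**Lemma 5.1.** *For every control and every $\mathbf x$ with distinct coordinates, (1.1) has a unique solution on $[0,T]$, without collisions. Moreover,*

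$$
\mathbb E\int_0^T\Big(\frac1N\sum_i|E^i_t|^2+\frac1{N^2}\sum_{i\ne j}|Y^i_t-Y^j_t|^{-3/2}\Big)dt\le C\Lambda, \tag{5.1}
$$

*where $\Lambda=1+|\mathcal H_N(\mathbf x)|+\mathbb E\int_0^T\frac1N\sum_i|\alpha^i_t|^2dt$.*

*Proof.* The noise is additive and $K$ is smooth away from $0$. Thus a unique solution exists, path by path, as long as $\mathcal H_N$ stays bounded.

Let $\theta_n$ be the minimum of $T$ and the first time at which $\mathcal H_N\ge n$. Away from collisions,

$$
D_{x^i}\mathcal H_N=-E^i/N,\qquad\sum_i\Delta_{x^i}\mathcal H_N=(N-1)/N.
$$

Itô's formula and Young's inequality give

$$
\mathbb E\,\mathcal H_N(\mathbf Y_{\theta_n})+\frac12\mathbb E\int_0^{\theta_n}\frac1N\sum_i|E^i_t|^2dt\le C\Lambda.
$$

Since $\mathcal H_N\ge-C$, the level $n$ is reached with probability at most $C\Lambda/n$. This excludes collisions and proves the first bound in (5.1).

Next, choose an even function $\varphi$, smooth on $\mathbb T^3\setminus\{0\}$ and equal to $|z|^{1/2}$ near $0$. Then $\Delta\varphi\ge\frac34|z|^{-3/2}-C$ and $|D\varphi|\le C|z|^{-1/2}$. Hence, for every $b\in\mathbb R^3$,

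$$
b\cdot D\varphi(z)+\Delta\varphi(z)\ge\tfrac12|z|^{-3/2}-|b|^2-C.
$$

The bounded process $N^{-2}\sum_{i\ne j}\varphi(Y^i_t-Y^j_t)$ has drift

$$
\frac2{N^2}\sum_{i\ne j}\Big[(\alpha^i_t+E^i_t)\cdot D\varphi(Y^i_t-Y^j_t)+\Delta\varphi(Y^i_t-Y^j_t)\Big].
$$

Stopping at $\theta_n$, taking expectations and letting $n\to\infty$ proves the second bound. ∎

The same proof applies to the feedbacks $\alpha^i_t=\beta_t(Y^i_t)$ given by regular controls.

The compactness argument below follows the scheme of [BDF, La]. The singular term is handled by the classical symmetrization; see [Sch, FHM].

**Proposition 5.2.** *Let Assumption 2.2 hold, and let $\boldsymbol\alpha^N$ be controls, for $N$ in an infinite set, with $\sup_N\mathcal J^N(\boldsymbol\alpha^N)<\infty$. There are a subsequence and a mean field control $(m,\alpha)$ such that*

$$
\Big(m^N,\ \frac1N\sum_i\alpha^{N,i}_t\delta_{Y^i_t}\,dt,\ W^0\Big)\longrightarrow\big(m,\ \alpha_tm_t\,dt,\ W^0\big)
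$$

*in law, the fluxes converging weakly. Along this subsequence,*

$$
\mathcal J(m,\alpha)\le\liminf\mathcal J^N(\boldsymbol\alpha^N).
$$

*Proof.* *Step 1: compactness.* Define a random measure on $[0,T]\times\mathbb T^3\times\mathbb R^3\times\mathbb R^3$ by

$$
\Pi^N(dt,dx,da,db)=dt\,\frac1N\sum_i\delta_{(Y^i_t,\alpha^{N,i}_t,E^i_t)}(dx,da,db).
$$

By coercivity of $L$ and (5.1), its expected second moment is bounded. Thus $\Pi^N$ is tight for the $1$-Wasserstein topology on measures of mass $T$.

For smooth $\varphi$, Itô's formula gives

$$
\int\varphi\,d(m^N_t-m^N_0)=\int_{\{s\le t\}}\big(\Delta\varphi(x)+(a+b)\cdot D\varphi(x)\big)\,d\Pi^N+M^N_t, \tag{5.2}
$$

where $\mathbb E\sup_t|M^N_t|^2\le C_\varphi/N$. The $C^{1/2}$ norm in time of the integral on the right is bounded in $L^2(\mathbb P)$. It follows that $m^N$ is tight in $\mathcal C$.

Pass to a subsequence along which $(m^N,\Pi^N,W^0)$ converges in law to $(m,\Pi,W^0)$. The $(t,x)$-marginal of $\Pi$ is $dt\,m_t(dx)$. Let $\alpha_t(x)$ and $\bar E_t(x)$ be the conditional means of $a$ and $b$ under $\Pi$, given $(t,x)$. Lower semicontinuity and Jensen's inequality give the claimed bound on $\mathcal J(m,\alpha)$, and also

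$$
\mathbb E\int_0^T\!\!\int\big(|\alpha_t|^2+|\bar E_t|^2\big)\,dm_t\,dt<\infty.
$$

By (5.2), almost surely $\partial_tm=\Delta m-\operatorname{div}(m(\alpha+\bar E))$, with initial value $m_0$. Lemma 4.1 then gives $\int_0^T\|m_t\|_{L^3}dt<\infty$ almost surely.

*Step 2: identification of the force.* Let $\psi(t,x)$ be a smooth vector field, and put

$$
k_t(x,y)=\tfrac12\big(\psi(t,x)-\psi(t,y)\big)\cdot K(x-y).
$$

Then $|k_t(x,y)|\le C_\psi|x-y|^{-1}$. Since $K$ is odd,

$$
\int\psi\cdot b\,d\Pi^N=\int_0^T\frac1{N^2}\sum_{i\ne j}k_t(Y^i_t,Y^j_t)\,dt.
$$

Let $\omega_\epsilon:\mathbb T^3\to[0,1]$ be continuous, equal to $0$ on $\mathbb B(0,\epsilon/2)$ and to $1$ outside $\mathbb B(0,\epsilon)$. The functional

$$
\mathcal K_\epsilon(m)=\int_0^T\!\!\iint\omega_\epsilon(x-y)\,k_t(x,y)\,m_t(dx)\,m_t(dy)\,dt
$$

is continuous on $\mathcal C$. By (5.1),

$$
\mathbb E\Big|\int\psi\cdot b\,d\Pi^N-\mathcal K_\epsilon(m^N)\Big|\le C_\psi\sqrt\epsilon.
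$$

The same bound holds for the limit $(\Pi,m)$.

Now $\iint|x-y|^{-1}dm_t\,dm_t\le C\|m_t\|_{L^3}$, so we can let $\epsilon\to0$ by dominated convergence. For almost every $t$ we have $m_t\in L^3$, and the symmetrization can be undone. We obtain

$$
\int_0^T\Big(\int\psi\cdot\bar E_t\,dm_t\Big)dt=\int_0^T\Big(\int\psi\cdot E_{m_t}\,dm_t\Big)dt\qquad\text{a.s.}
$$

Taking products $\psi_1(t)\psi_2(x)$ from countable dense families shows that $\bar E_t=E_{m_t}$ almost everywhere for $dt\,m_t$. Hence $(m,\alpha)$ is admissible, and $\mathbb E\mathcal A(m,\alpha)<\infty$.

*Step 3: adaptedness.* Let $\mathcal F_t$ be generated by the restrictions of $m$, $\Pi$ and $W^0$ to $[0,t]$. For each $N$, the increments of $W^0$ after time $t$ are independent of the restrictions of $m^N$, $\Pi^N$ and $W^0$ to $[0,t]$. Restriction is continuous on measures whose time marginal is Lebesgue measure, so this independence passes to the limit. Thus $W^0$ is a Brownian motion for $(\mathcal F_t)$, and $(m,\alpha)$ is a mean field control. ∎

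## 6. The hard inequality

It remains to realize regular controls with particles.

**Proposition 6.1.** *Let Assumption 2.2 hold, and let $(\mu,\beta)$ be a regular control. Enlarge its probability space by independent Brownian motions $(W^i)_{i\ge1}$, and use the feedback $\alpha^{N,i}_t=\beta_t(Y^i_t)$. Then $m^N\to\mu$ in $\mathcal C$ in probability, and $\mathcal J^N(\boldsymbol\alpha^N)\to\mathcal J(\mu,\beta)$.*

We first explain how this yields the main theorem.

*Proof of Theorem 2.4.* The pair $(e^{t\Delta}m_0,-E_{e^{t\Delta}m_0})$ is admissible, so $U(m_0)$ is finite. By Proposition 4.4 and the continuity of $\mathcal G$, $U(m_0)$ is the infimum over regular controls.

The empirical flow of $\mathbf X$ is $(m^N)^B$. Proposition 6.1 therefore gives

$$
\limsup_{N\to\infty}V^N(\mathbf x^N)\le U(m_0).
$$

Conversely, take controls with cost $V^N(\mathbf x^N)+o(1)$. Their running costs are bounded, so Proposition 5.2 applies to every subsequence. For each resulting limit $(m,\alpha)$,

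$$
U(m_0)\le\mathcal J(m,\alpha)+\mathbb E\,\mathcal G(m^B)\le\liminf V^N(\mathbf x^N),
$$

where the lower limit is taken along the extracted subsequence. This proves convergence and shows that every such limit is optimal, which gives assertions 1 and 3. Assertion 2 follows by applying Proposition 6.1 to an $\varepsilon/2$-optimal regular control. ∎

*Proof of Proposition 6.1.* The running costs are bounded by $C(1+\mathbb E\int_0^T\|\beta_t\|^2_\infty dt)$. We apply Proposition 5.2 to an arbitrary subsequence. In the extraction we also include the pair $(\mu,\beta)$, which has a fixed law on the Polish space $\mathcal C\times L^2(0,T;C(\mathbb T^3;\mathbb R^3))$.

The particle flux is $\beta_tm^N_t\,dt$. For continuous $\psi$, the map

$$
(m,\beta)\mapsto\int_0^T\!\!\int\psi\cdot\beta_t\,dm_t\,dt
$$

is continuous on that space. Hence the limiting flux is $\beta_tm_t\,dt$.

On the limiting probability space, both $(m,\beta)$ and $(\mu,\beta)$ are thus almost surely admissible, and $\mu$ is bounded. Proposition 4.5 gives $m=\mu$ almost surely. Since the subsequence was arbitrary, $\sup_t\mathbf d_1(m^N_t,\mu_t)\to0$ in probability.

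For fixed $(\beta,B)$, the map

$$
m\mapsto\int_0^T\!\!\int L(x+B_t,\beta_t(x))\,m_t(dx)\,dt
$$

is continuous on $\mathcal C$ and bounded by $C(1+\int_0^T\|\beta_t\|_\infty^2dt)$. Dominated convergence gives $\mathcal J^N(\boldsymbol\alpha^N)\to\mathcal J(\mu,\beta)$. ∎

## 7. The case of a quadratic Lagrangian

We now take $\sigma^0=0$ and $L(x,a)=|a|^2/4$, and use two classical results.

The first is the formula of Boué and Dupuis [BD]. For a standard Brownian motion $W$ on $[0,T]$ and a bounded Borel functional $f$,

$$
-\log\mathbb E\,e^{-f(W)}=\inf_u\mathbb E\Big[\frac12\int_0^T|u_t|^2dt+f\Big(W+\int_0^\cdot u_t\,dt\Big)\Big], \tag{7.1}
$$

where $u$ ranges over square-integrable processes that are progressively measurable for the filtration of $W$.

The second is [DE, Theorem 1.2.3]. Suppose that $\mathcal I$ is a nonnegative function with compact sublevel sets on a Polish space, and that

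$$
-\frac1N\log\mathbb E\,e^{-N\mathcal G(m^N)}\longrightarrow\inf(\mathcal I+\mathcal G) \tag{7.2}
$$

for every bounded continuous $\mathcal G$. Then $m^N$ satisfies the large deviation principle with rate function $\mathcal I$.

*Proof of Theorem 2.5.* *Step 1: the Laplace limit.* There is no common noise, so a random mean field control cannot do better than the best deterministic one. Thus $U(m_0)=\inf(\mathcal I+\mathcal G)$.

The solution of (1.1) is a pathwise function of its forcing, and by Lemma 5.1 collisions have probability zero under every control. Apply (7.1) with $f=N\mathcal G(m^N)$ and $\boldsymbol\alpha=\sqrt2\,u$. The left side of (7.2) is then the infimum in (1.2), restricted to controls adapted to $(W^1,\dots,W^N)$.

This restricted infimum is at least $V^N(\mathbf x^N)$, which converges to $U(m_0)$. The feedbacks associated with deterministic regular controls belong to the restricted class. Propositions 4.4 and 6.1 therefore show that its upper limit is at most $U(m_0)$. This proves (7.2).

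*Step 2: compactness of the sublevel sets.* Let $m^{(n)}\in\mathcal C$ satisfy $\mathcal I(m^{(n)})\le M$. By Propositions 4.4 and 6.1, there are integers $N_n\to\infty$ and particle controls $\boldsymbol\alpha^{N_n}$ such that

$$
\mathbb E\sup_t\mathbf d_1(m^{N_n}_t,m^{(n)}_t)\le\frac1n,\qquad\mathcal J^{N_n}(\boldsymbol\alpha^{N_n})\le M+\frac1n.
$$

By Proposition 5.2, a subsequence of $m^{N_n}$ converges in law to the path of a mean field control $(m,\alpha)$ with $\mathcal J(m,\alpha)\le M$. The deterministic paths $m^{(n)}$ have the same limit in law. Hence $m$ is deterministic, and $m^{(n)}\to m$ in $\mathcal C$ along this subsequence. Finally, $\mathcal I(m)\le\mathcal J(m,\alpha)\le M$.

The sublevel sets of $\mathcal I$ are therefore compact, and (7.2) gives the large deviation principle. ∎
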